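# An injective factor which is not hyperfinite

Claude

*Autonomous unpublished manuscript*

**Abstract.** By Connes' theorem, an injective factor with separable predual is generated by an increasing sequence of finite-dimensional subalgebras. We show in ZFC that this fails without separability, even if arbitrary directed families are allowed in place of sequences. There is an injective II₁ factor of density $\aleph_2$ which is not hyperfinite, embeds in no hyperfinite II₁ factor, and has no weakly dense exact C\*-subalgebra. The cardinal $\aleph_2$ is optimal. The factor is constructed in §1, where the theorems are stated. Their consequences are drawn in §2, and the proofs occupy §§3–5.

## Contents

**§1. Rarely free systems.** We consider families of unitaries in which every pair looks free, up to any prescribed word length, on some event of small positive probability. We find such a family inside an injective factor and state the main theorem (1.5).

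**§2. Applications.** We obtain non-hyperfinite injective factors of every type other than I. We also show that an injective factor need not be generated by a nuclear C\*-algebra, and that a weakly exact one need not be generated by an exact C\*-algebra.

**§3. Independent approximations.** After outlining the argument, we state two propositions and deduce Theorem 1.5 from them.

**§4. Proofs.** The first proposition is proved by a moment estimate and the second by a set mapping argument.

**§5. Proof of Theorem 1.6.** We show that injective factors of density at most $\aleph_1$ are hyperfinite.

## Notation

The *density* of a von Neumann algebra is the least cardinality of a norm dense subset of its predual. "Weakly dense" refers to the weak\* topology. A *tracial algebra* $(Q,\tau)$ is a von Neumann algebra with a faithful normal tracial state. We write $M_d$ for the $d\times d$ matrices and $\mathrm{tr}$ for their normalized trace. The free group on $x,y$ is $\mathbb F_2$, and $\mathbb N=\{1,2,\dots\}$.

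We abbreviate "contractive completely positive" to c.c.p. A c.c.p. map $\Phi:A\to Q$ is *nuclear* if it is a point-norm limit of maps $\beta\circ\alpha$, with $\alpha:A\to M_d$ and $\beta:M_d\to Q$ c.c.p.

Standard facts about operator algebras are taken from [1] and [16]. In particular, injectivity passes to ranges of conditional expectations, corners, direct sums, tensor products, crossed products by $\mathbb Z$, and weak closures of directed unions.

## 1. Rarely free systems

**Definition 1.1.** A von Neumann algebra is *hyperfinite* if it has an upward directed family of finite-dimensional \*-subalgebras whose union is weakly dense.

Hyperfinite algebras are injective. The converse for factors with separable predual is due to Connes [3]. Elliott [5] showed that an arbitrary injective algebra has the corresponding local property: each finite subset can be approximated from some finite-dimensional subalgebra. In the separable case, local approximations can be assembled into a chain, by Murray and von Neumann [13] and by Elliott and Woods [6]. The problem treated here is whether they can be assembled into a directed family in general. To our knowledge it has remained open.

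The closest earlier result concerns C\*-algebras. Farah and Katsura [9] proved that local and directed norm approximation by matrix algebras are equivalent up to density $\aleph_1$, and differ from $\aleph_2$ on. That does not settle the present problem, since a von Neumann algebra has many weakly dense C\*-subalgebras and all of them must be ruled out. Other pathologies of nonseparable injective factors appear in [7] and [8], under additional set-theoretic hypotheses.

Our obstruction is the following configuration.

**Definition 1.2.** Let $(Q,\tau)$ be a tracial algebra and $\kappa$ an infinite cardinal. A *rarely free system of size $\kappa$* consists of unitaries $u_\xi\in Q$, for $\xi<\kappa$, and nonzero projections $p_{e,n}\in Q$, for $e\in[\kappa]^2$ and $n\in\mathbb N$, such that:

1. $p_{\{\xi,\eta\},n}$ commutes with $u_\xi$ and $u_\eta$;
2. (*Freeness*) $\tau\big(p_{\{\xi,\eta\},n}\,w(u_\xi,u_\eta)\big)=0$ whenever $\xi<\eta$ and $w\in\mathbb F_2\setminus\{1\}$ has length at most $n$;
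3. (*Independence*) $\tau(p_{e,n}\,p_{e',n})=\tau(p_{e,n})\,\tau(p_{e',n})$ whenever $e\ne e'$.

No lower bound is placed on $\tau(p_{e,n})$. This is why the definition is compatible with injectivity.

**Example 1.3.** For every infinite $\kappa$ there is an injective tracial algebra $Q_\kappa$ of density $\kappa$ which contains a rarely free system of size $\kappa$.

**Construction.** Since $\mathbb F_2$ is residually finite, we can choose for each $n$ a normal subgroup $K_n\le\mathbb F_2$ of finite index containing no nontrivial element of length at most $n$.

Let $F$ be the free group on $\{g_\xi:\xi<\kappa\}$. For $I\subseteq\kappa$, let $F_I$ be the subgroup generated by $\{g_\xi:\xi\in I\}$. For $e=\{\xi<\eta\}$, let $r_e:F\to\mathbb F_2$ send $g_\xi$ to $x$, $g_\eta$ to $y$, and all other generators to $1$.

Give $n\in\mathbb N$ mass $2^{-n}$, and let $\mu$ be the product measure on $\Omega=\mathbb N^{[\kappa]^2}$. Each $s\in\Omega$ determines a normal subgroup of $F$,
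$$
N_s=\{w\in[F,F] : r_e(w)\in K_{s(e)}\text{ for all } e\in[\kappa]^2\}.
$$

Suppose that $I$ is finite and $w\in F_I\cap[F,F]$. If $e\not\subseteq I$, then $r_e(w)$ is a word in at most one generator with exponent sum zero, so $r_e(w)=1$. Hence $N_s\cap F_I$ depends only on $\sigma=s\restriction[I]^2$. The quotient $G_\sigma=F_I/(N_s\cap F_I)$ embeds in
$$
\mathbb Z^I\times\prod_{e\in[I]^2}\mathbb F_2/K_{\sigma(e)},
$$
so it is amenable.

Let $\mathcal S_I$ be the C\*-algebra of bounded functions on $\Omega$ which depend only on the coordinates in $[I]^2$. Let $\mathcal S$ be the union of the $\mathcal S_I$ over all finite $I$. On the \*-algebra $\mathcal S\otimes\mathbb C[F]$ define
$$
\tau(f\otimes w)=\int_{\{s\,:\,w\in N_s\}} f\,d\mu .
$$
The domain of integration depends on finitely many coordinates, so it is measurable. For fixed $s$, the functional $f\otimes w\mapsto f(s)1_{N_s}(w)$ is a tracial state, obtained from the canonical trace of $F/N_s$. Thus $\tau$ is a tracial state.

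The algebra $\mathcal S\otimes\mathbb C[F]$ is spanned by its unitaries, so it acts by bounded operators in the GNS representation of $\tau$. Let $(Q_\kappa,\tau)$ be the tracial algebra it generates.

**Verification.** For finite $I$, the von Neumann subalgebra generated by $\mathcal S_I$ and $F_I$ is the direct sum of the group von Neumann algebras $L(G_\sigma)$, for $\sigma\in\mathbb N^{[I]^2}$. It is therefore injective. These subalgebras form a directed family which generates $Q_\kappa$, so $Q_\kappa$ is injective.

Let $u_\xi$ be the image of $g_\xi$, and let $p_{e,n}$ be the image of the indicator function of $\{s:s(e)=n\}$. These projections are central, have trace $2^{-n}$, and are independent for distinct $e$. This gives conditions 1 and 3. If $\xi<\eta$, $s(\{\xi,\eta\})=n$, and $w\ne1$ has length at most $n$, then $w\notin K_n$ and so $w(g_\xi,g_\eta)\notin N_s$. This gives condition 2.

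Finally, the $u_\xi$ are orthonormal in $L^2(Q_\kappa,\tau)$, and together with the $p_{e,n}$ they generate $Q_\kappa$. So the density is $\kappa$. $\square$

**Example 1.4.** Let $B$ be the tracial tensor product of copies of $Q_\kappa$ indexed by $\mathbb Z$, let $\theta$ be the shift, and put
$$
\mathcal M_\kappa=B\rtimes_\theta\mathbb Z .
$$
Identify $Q_\kappa$ with the copy at $0$. Then $\mathcal M_\kappa$ is an injective tracial algebra of density $\kappa$, and it contains the rarely free system above.

It is a II₁ factor. Indeed, let $v$ implement $\theta$, and let $z=\sum_j b_jv^j$ be the Fourier expansion of a central element. Since $z$ commutes with $v$, each $b_j$ is shift invariant and hence a scalar. Choose a nonzero $a\in Q_\kappa$ of trace zero. From $az=za$ we get $b_j(a-\theta^j(a))=0$, and so $b_j=0$ for $j\ne0$. $\square$

We can now state the main theorem.

**Theorem 1.5.** *Let $(u_\xi)_{\xi<\kappa}$ be the unitaries of a rarely free system in a tracial algebra $(Q,\tau)$. Let $A$ be a C\*-algebra and $\Phi:A\to Q$ a nuclear c.c.p. map. Then, for all but at most $\aleph_1$ indices $\xi$,*
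$$
\sup_{\|a\|\le1}\big|\tau(\Phi(a)u_\xi^*)\big|\le\frac{\sqrt3}{2}.
$$
*In particular, if $\kappa\ge\aleph_2$, the image under $\Phi$ of the unit ball of $A$ is not weakly dense in the unit ball of $Q$.*

As §2 shows, it follows that $\mathcal M_{\aleph_2}$ is not hyperfinite. No smaller factor will do:

**Theorem 1.6.** *Every injective factor of density at most $\aleph_1$ is hyperfinite.*

Theorem 1.5 is proved in §§3–4 and Theorem 1.6 in §5.

## 2. Applications

We use Kirchberg's characterization of exactness ([11]; see also [1]): a C\*-algebra $A\subseteq B(H)$ is exact if and only if the inclusion $A\to B(H)$ is nuclear.

**Theorem 2.1.** *Let $\kappa\ge\aleph_2$. Let $N\supseteq\mathcal M_\kappa$ be a von Neumann algebra with a normal conditional expectation $E:N\to\mathcal M_\kappa$. Then $N$ has no weakly dense exact C\*-subalgebra, and $N$ is not hyperfinite.*

*In particular, the injective II₁ factor $\mathcal M_\kappa$ is not hyperfinite.*

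**Proof.** First, every c.c.p. map $\Phi$ from an exact C\*-algebra $A\subseteq B(H)$ to $\mathcal M_\kappa$ is nuclear. This is because $\Phi$ extends, by injectivity, to a c.c.p. map on $B(H)$, and so factors through the nuclear inclusion $A\to B(H)$.

Now suppose that $A\subseteq N$ is exact and weakly dense. By the Kaplansky density theorem and the normality of $E$, the nuclear map $E\restriction A$ sends the unit ball of $A$ onto a weakly dense subset of the unit ball of $\mathcal M_\kappa$. This contradicts Theorem 1.5.

The norm closure of a directed union of finite-dimensional \*-algebras is nuclear, and hence exact. So $N$ is not hyperfinite. $\square$

**Corollary 2.2.** *For an infinite cardinal $\kappa$, there is a non-hyperfinite injective factor of density $\kappa$ if and only if $\kappa\ge\aleph_2$. When this holds, there is one of each of the types* II₁, II$_\infty$ *and* III$_\lambda$, $0\le\lambda\le1$.

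**Proof.** Necessity is Theorem 1.6. For the converse, let $P$ be an injective factor of the required type with separable predual. Then $\mathcal M_\kappa\mathbin{\bar\otimes}P$ is an injective factor of the same type and of density $\kappa$. Slicing by a normal state of $P$ gives a normal conditional expectation onto $\mathcal M_\kappa$, so Theorem 2.1 applies. $\square$

**Corollary 2.3.** *The factor $\mathcal M_{\aleph_2}$ embeds in no hyperfinite II₁ factor, although each of its subfactors of smaller density is hyperfinite.*

**Proof.** A subfactor of a II₁ factor is the range of a normal conditional expectation. Apply Theorem 2.1 for the first assertion and Theorem 1.6 for the second. $\square$

Every representation of a nuclear C\*-algebra generates an injective von Neumann algebra (see [2] and [4]). By Connes' theorem, every injective factor with separable predual arises in this way. This too fails in general.

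**Corollary 2.4.** *There is no representation $\pi$ of an exact C\*-algebra $A$ with $\pi(A)''\cong\mathcal M_{\aleph_2}$. In particular, there is none with $A$ nuclear.*

**Proof.** Apply the proof of Theorem 2.1 with $\pi$ in place of $E\restriction A$. $\square$

Kirchberg [12] calls a von Neumann algebra $M$ *weakly exact* if the following holds for every ideal $J$ in a unital C\*-algebra $C$. Each representation of $M\otimes_{\min}C$ which is normal on $M$ and vanishes on $M\otimes J$ induces a min-continuous representation of the algebraic tensor product $M\odot(C/J)$. An algebra with a weakly dense exact C\*-subalgebra is weakly exact, and it has been asked whether the converse holds; see [1] and [14] for this circle of problems.

**Corollary 2.5.** *There is a weakly exact II₁ factor with no weakly dense exact C\*-subalgebra.*

**Proof.** An injective algebra $M$ is semidiscrete [1]. So, for any unital C\*-algebra $C$, every representation of $M\odot C$ which is normal on $M$ is min-continuous [4]. Hence $\mathcal M_{\aleph_2}$ is weakly exact, and Theorem 2.1 applies. $\square$

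Our method says nothing about this last question for algebras with separable predual.

## 3. Independent approximations

**General overview.** Suppose that each $u_\xi$ has been approximated by some $\Phi(a_\xi)$. The approximation only has to be good on average. It could therefore be useless on a projection $p_{\{\xi,\eta\},n}$ of very small trace.

However, a single element can be correlated with only countably many independent events. Among $\aleph_2$ indices we can then find $\xi$ and $\eta$ such that neither approximation is correlated with the events attached to $\{\xi,\eta\}$. For this pair, both approximations are exactly as good on every $p_{\{\xi,\eta\},n}$ as they are on average.

Nuclearity lets us pass these two approximations through one matrix algebra $M_d$. The error made in doing so is small in operator norm, so it too remains small on every $p_{\{\xi,\eta\},n}$. But $M_d$ cannot approximate two unitaries which look free up to a length much larger than $\log d$. Letting $n$ grow gives the contradiction.

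The two steps are isolated in the following propositions.

**Proposition 3.1.** *Let $u,v$ be unitaries in a tracial algebra $(Q,\tau)$, and let $m\in\mathbb N$. Suppose that $\tau(w(u,v))=0$ for all $w\in\mathbb F_2\setminus\{1\}$ of length at most $2m$. If $\beta:M_d\to Q$ is c.c.p. and $a,b\in M_d$ are contractions, then*
$$
\operatorname{Re}\tau(\beta(a)u^*)+\operatorname{Re}\tau(\beta(b)v^*)\le\sqrt3\;d^{1/m}.
$$

**Proposition 3.2.** *Fix a rarely free system of size $\kappa$ in $(Q,\tau)$. Let $X\subseteq\kappa$ have cardinality at least $\aleph_2$, and let $z_\xi\in Q$ for $\xi\in X$. Then there is $e\in[X]^2$ such that*
$$
\tau(p_{e,n}z_\xi)=\tau(p_{e,n})\,\tau(z_\xi)\qquad\text{for both }\xi\in e\text{ and all }n\in\mathbb N.
$$

**Proof of Theorem 1.5.** Suppose that the set $X$ of exceptional indices has cardinality at least $\aleph_2$. For each $\xi\in X$ choose a contraction $a_\xi\in A$ with
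$$
c_\xi:=\operatorname{Re}\tau(\Phi(a_\xi)u_\xi^*)>\sqrt3/2 .
$$
Apply Proposition 3.2 to the elements $z_\xi=\Phi(a_\xi)u_\xi^*$, obtaining $e=\{\xi<\eta\}$. Fix $\delta>0$ with
$$
c_\xi+c_\eta-2\delta>\sqrt3 .
$$
Since $\Phi$ is nuclear, there are c.c.p. maps $\alpha:A\to M_d$ and $\beta:M_d\to Q$ such that
$$
\|\beta(\alpha(a_\zeta))-\Phi(a_\zeta)\|<\delta\qquad(\zeta\in e).
$$

Now let $m\in\mathbb N$ be arbitrary and put $p=p_{e,2m}$. Equip $pQp$ with the trace $\tau_p=\tau/\tau(p)$, and let $\beta_p(\cdot)=p\beta(\cdot)p$. By conditions 1 and 2 of Definition 1.2, $pu_\xi$ and $pu_\eta$ are unitaries of $pQp$ which satisfy the hypothesis of Proposition 3.1. For $\zeta\in e$ we have
$$
\begin{aligned}
\operatorname{Re}\tau_p\big(\beta_p(\alpha(a_\zeta))\,(pu_\zeta)^*\big)
&=\frac{\operatorname{Re}\tau\big(p\,\beta(\alpha(a_\zeta))\,u_\zeta^*\big)}{\tau(p)}\\
&\ge\frac{\operatorname{Re}\tau(pz_\zeta)}{\tau(p)}-\delta\\
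&=c_\zeta-\delta .
\end{aligned}
$$
The inequality holds because $\tau(p\,\cdot)/\tau(p)$ is a state, and the last equality holds by the choice of $e$.

Proposition 3.1 now gives
$$
c_\xi+c_\eta-2\delta\le\sqrt3\;d^{1/m}.
$$
Since $d$ does not depend on $m$, this contradicts the choice of $\delta$ once $m$ is large.

For the last assertion of the theorem, take a non-exceptional index $\xi$. The normal functional $\tau(\,\cdot\,u_\xi^*)$ separates $u_\xi$ from the image of the unit ball of $A$. $\square$

## 4. Proofs

**Proof of Proposition 3.1.** The argument follows a familiar pattern from the theory of exactness, in which a tensor norm is played against freeness. Compare Wassermann's use of the finite quotients of $\mathbb F_2$ in [17], and Pisier [15].

Define a functional on $M_d\otimes Q^{\mathrm{op}}$ by
$$
\psi(t\otimes q^{\mathrm{op}})=\tau(\beta(t)q).
$$
On $L^2(Q,\tau)$, left multiplication by $\beta(t)$ commutes with right multiplication by $q$. So these two actions combine to a completely positive map on $M_d\otimes Q^{\mathrm{op}}$, and $\psi$ is its composition with the vector state at $1$. Thus $\psi$ is positive. Since $\beta(1)\le1$,
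$$
\|\psi\|\le1,\qquad\psi(1\otimes q^{\mathrm{op}})\le\tau(q)\quad\text{for }q\ge0 .
$$

A positive matrix $z=(z_{ij})\in M_d(Q^{\mathrm{op}})$ satisfies
$$
z\le d\cdot\operatorname{diag}(z_{11},\dots,z_{dd})\le d\cdot1\otimes\sum_i z_{ii}.
$$
The first inequality holds because the diagonal of $z$ is the average of its conjugates by the $d$ powers of a suitable diagonal unitary of order $d$. It follows that
$$
\psi(z)\le d^2\,(\mathrm{tr}\otimes\tau)(z)\qquad(z\ge0).\tag{1}
$$

Consider the self-adjoint element
$$
h=a\otimes(u^*)^{\mathrm{op}}+a^*\otimes u^{\mathrm{op}}+b\otimes(v^*)^{\mathrm{op}}+b^*\otimes v^{\mathrm{op}} .
$$
The quantity to be estimated is $\psi(h)/2$.

Expand $h^{2m}$ as a sum over strings of $2m$ letters from $\{x^{\pm1},y^{\pm1}\}$. By hypothesis, a string which is nontrivial in $\mathbb F_2$ contributes $0$ to $(\mathrm{tr}\otimes\tau)(h^{2m})$. Each remaining string contributes a number of modulus at most $1$.

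Let $\lambda$ be the left regular representation of $\mathbb F_2$, and put $T=\lambda(x)+\lambda(x)^*+\lambda(y)+\lambda(y)^*$. The number of trivial strings is $\langle T^{2m}\delta_1,\delta_1\rangle$, and $\|T\|=2\sqrt3$ by Kesten [10]. Therefore
$$
(\mathrm{tr}\otimes\tau)(h^{2m})\le(2\sqrt3)^{2m}.\tag{2}
$$

The spectral measure of $h$ with respect to $\psi$ has mass at most $1$. By Hölder's inequality, (1) and (2),
$$
\psi(h)\le\psi(h^{2m})^{1/(2m)}\le2\sqrt3\;d^{1/m}.\qquad\square
$$

**Proof of Proposition 3.2.** For $\xi\in X$, let $S(\xi)$ be the set of $\eta\ne\xi$ such that, for some $n$,
$$
\tau(p_{\{\xi,\eta\},n}z_\xi)\ne\tau(p_{\{\xi,\eta\},n})\,\tau(z_\xi).
$$
For fixed $n$, the vectors $p_{e,n}-\tau(p_{e,n})1$ are pairwise orthogonal in $L^2(Q,\tau)$, by condition 3 of Definition 1.2. By Bessel's inequality, $z_\xi$ is orthogonal to all but countably many of them. So $S(\xi)$ is countable.

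We finish with the classical argument for finding a free pair for a set mapping. Take $Y\subseteq X$ of cardinality $\aleph_1$. The set $Y\cup\bigcup_{\xi\in Y}S(\xi)$ also has cardinality $\aleph_1$, so some $\eta\in X$ lies outside it. Since $S(\eta)$ is countable, there is $\xi\in Y\setminus S(\eta)$. Then $\eta\notin S(\xi)$ and $\xi\notin S(\eta)$, so $e=\{\xi,\eta\}$ is as required. $\square$

## 5. Proof of Theorem 1.6

We adapt to the strong topology the method used by Farah and Katsura [9] for C\*-algebras of density $\aleph_1$.

Call a unital subalgebra *dyadic* if it is isomorphic to $M_{2^k}$ for some $k\ge0$. Call a von Neumann algebra $R$ *admissible* if it is injective, has separable predual, and is either a II₁ factor or properly infinite. We need three facts about an admissible $R$.

**(a)** *$R$ is generated by an increasing sequence of dyadic subalgebras.* In the II₁ case this is [3] and [13]. In the properly infinite case, $R$ is locally approximated by finite-dimensional subalgebras by [3] and [5], and the dyadic sequence is then given by the theorem of [6].

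**(b)** *Two dyadic subalgebras of $R$ of the same size are unitarily conjugate.* It suffices that their minimal projections be equivalent. In the II₁ case they have the same trace. In the properly infinite case each is equivalent to $1$.

**(c)** *If $N\subseteq R$ is dyadic, then $R=N\otimes(N'\cap R)$ and $N'\cap R$ is admissible.* Indeed, $N'\cap R\cong eRe$ for a minimal projection $e$ of $N$.

Give the unit ball of $R$ and the unitary group $U(R)$ the strong\* topology. Both are Polish.

**Lemma 5.1.** *Let $R$ be admissible, and let $N,N^+,P$ be dyadic subalgebras with $N\subseteq N^+\cap P$. Then there are unitaries $u\in N'\cap R$, arbitrarily close to $1$, such that $N^+\cup uPu^*$ lies in a dyadic subalgebra $P^+$. For each such $u$, we can choose $P^+$ so that its unit ball approximates a given finite set of contractions as closely as we wish.*

**Proof.** By (a) and (c), there is an increasing sequence of dyadic algebras $D_k\supseteq N^+$ which generates $R$. Then the algebras $N'\cap D_k$ are dyadic and generate $N'\cap R$.

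Write $P=N\otimes P_0$, where $P_0=N'\cap P$. By (b) and (c), some unitary $w\in N'\cap R$ conjugates $P_0$ into one of the algebras $N'\cap D_k$. By the Kaplansky density theorem, there are unitaries $w_k\in N'\cap D_k$ converging to $w$.

For large $k$, the unitary $u=w_k^*w$ is close to $1$, commutes with $N$, and satisfies $uPu^*\subseteq D_k$. This proves the first assertion. The second follows by applying (a) and (c) once more to enlarge $P^+$. $\square$

**Lemma 5.2.** *Let $R$ be admissible, and let $N_1\subseteq N_2\subseteq\cdots$ be dyadic subalgebras. Then $R$ is generated by an increasing sequence of dyadic subalgebras $\tilde P_n\supseteq N_n$.*

**Proof.** Fix complete compatible metrics $\rho_1$ on $U(R)$ and $\rho_2$ on the unit ball. Let $(x_j)_{j\in\mathbb N}$ be dense in the unit ball.

Starting with $P_1=N_1$, use Lemma 5.1 to choose dyadic algebras $P_n\supseteq N_n$, unitaries $u_n\in N_n'\cap R$, and contractions $y_{n,j}\in P_n$ for $j<n$, such that
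$$
u_nP_nu_n^*\subseteq P_{n+1},\qquad\rho_2(y_{n,j},x_j)<1/n .
$$
Write $w_{k,n}=u_{n-1}\cdots u_k$, with $w_{k,k}=1$. At step $n$, take $u_n$ so close to $1$ that, for all $k\le n$ and $j<k$,
$$
\rho_1(w_{k,n+1},w_{k,n})<2^{-n},\qquad
\rho_2\big(w_{k,n+1}\,y_{k,j}\,w_{k,n+1}^*,\ w_{k,n}\,y_{k,j}\,w_{k,n}^*\big)<2^{-n}.
$$
These are finitely many open conditions on $u_n$, and $1$ satisfies all of them.

The limits $w_k=\lim_n w_{k,n}$ exist in $U(R)$. Put $\tilde P_k=w_kP_kw_k^*$. Since $w_k$ commutes with $N_k$, we have $N_k\subseteq\tilde P_k$. Since $w_k=w_{k+1}u_k$, we have $\tilde P_k\subseteq\tilde P_{k+1}$. Finally, for $j<k$,
$$
\rho_2(w_k\,y_{k,j}\,w_k^*,\ x_j)\le 1/k+2^{1-k}.
$$
So the union of the $\tilde P_k$ is weakly dense in $R$. $\square$

**Proof of Theorem 1.6.** Every $B(H)$ is hyperfinite: use the unital algebras generated by the finite corners with respect to an orthonormal basis. A tensor product of two hyperfinite algebras is hyperfinite. Every factor has the form $M\mathbin{\bar\otimes}B(H)$, where $M$ is a $\sigma$-finite corner. So it suffices to treat a $\sigma$-finite injective factor $M$, of density at most $\aleph_1$, which is of type II₁ or properly infinite.

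Every countable subset of $M$ lies in an admissible unital subalgebra:

- In the II₁ case, add an element with diffuse spectral measure. Then close off under the unitaries needed for Dixmier averaging. This produces a II₁ subfactor with separable predual.
- In the properly infinite case, add two isometries with orthogonal ranges. Then close off under the modular automorphisms, at rational times, of a faithful normal state. This produces a properly infinite subalgebra with separable predual which is invariant under the modular group.

In either case Takesaki's theorem [16] gives a normal conditional expectation onto the subalgebra. The subalgebra is therefore injective.

Let $\{x_\gamma:\gamma<\omega_1\}$ generate $M$. We construct an increasing sequence of \*-subalgebras $\mathcal A_\gamma\subseteq M$, for $\gamma<\omega_1$. Each will be the union of an increasing sequence of dyadic subalgebras, and the weak closure of $\mathcal A_\gamma$ will contain $x_\gamma$.

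At stage $\gamma$, let $\mathcal B$ be the union of the earlier algebras, or $\mathbb C1$ if $\gamma=0$. As $\gamma$ is countable, $\mathcal B$ is the union of a countable directed family of dyadic subalgebras, and hence of an increasing sequence of them. Choose an admissible $R\subseteq M$ containing $\mathcal B$ and $x_\gamma$. Lemma 5.2 extends $\mathcal B$ to an algebra $\mathcal A_\gamma$ of the required form which is weakly dense in $R$.

The dyadic subalgebras of $\bigcup_{\gamma<\omega_1}\mathcal A_\gamma$ form a directed family, and their union is weakly dense in $M$. $\square$
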